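# A Sharp Threshold for the Zero-Dispersion Limit of the Focusing mKdV Equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the real focusing mKdV equation on the line as the dispersion vanishes, in the setting of Lax and Levermore where the initial data converge in $L^2$. We show that the weak limit of the solutions can fail to exist. This happens at every positive time for an explicit odd profile with an $|x|^{-1/3}$ singularity, which is the strong limit of breathers of large order. The example is optimal on the Lebesgue scale: the limit exists for all times whenever the positive or the negative part of the profile is in $L^3$. No smoothness, shape or sign condition is needed, and the limit is given by a matching equation for a density of solitons. Both results follow from a comparison between the growth rates of Zakharov–Shabat solutions and their rotation numbers.

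## 1 Introduction and summary of results

When a conservation law is regularized by a small dispersive term, its shocks are replaced by rapid oscillations, and solutions can at best converge weakly. Lax and Levermore computed this weak limit for the Korteweg–de Vries (KdV) equation, after replacing a single-hump datum by multi-solitons that approach it in $L^2$ [1]. Their theory was extended to other data [2], to finer asymptotics [3], and to the defocusing Schrödinger hierarchy [4]. A recent preprint approaches KdV through large deviations of Airy lines [5]. In all these cases the KdV or Dirac spectral problem is self-adjoint.

This paper concerns the focusing modified KdV (mKdV) equation

$$u_t+6u^2u_x+\varepsilon^2u_{xxx}=0,\qquad u(x,0)=u_0^\varepsilon(x)\in\mathbb R,\qquad x\in\mathbb R, \tag{1}$$

whose spectral problem is not self-adjoint. Its solitons come in two signs, and it also has breathers, which correspond to complex eigenvalues. We ask the following question. *If $u_0^\varepsilon\to u_0$ in $L^2$, must the solutions $u^\varepsilon$ converge weakly?*

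The closest earlier work is that of Ercolani, Jin, Levermore and MacEvoy [6]. They carried out the Lax–Levermore strategy for (1), for a class of real profiles that contains the single humps. For general profiles the semiclassical spectrum is hard to control, as one knows from the focusing Schrödinger equation [7, 8]. Steps that change sign have been described by formal modulation theory [9]. We know of no published answer to the question above.

**Summary of results.** In general the answer is negative. Let $u_*$ be the odd function that vanishes for $|x|\geq\sqrt2$ and is the positive solution of

$$x=2\operatorname{Im}\,\big(u_*(x)^2-i\big)^{-1/2}\qquad\text{for }0<x<\sqrt2 . \tag{2}$$

It decreases on this interval and behaves like $x^{-1/3}$ at the origin. Hence $u_*\in L^p$ for every $p<3$.

***Theorem 1.*** *There is a family of real Schwartz data $u_0^\varepsilon\to u_*$ in $L^2$ such that, for every $t>0$, neither $u^\varepsilon(\cdot,t)$ nor its square converges in the sense of distributions as $\varepsilon\to0$.*

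Slightly more integrability, required of one sign only, rules this out. To describe the limit, associate with a real $u_0\in L^2$ the densities

$$n_y(\kappa)=\frac1\pi\int_{-\infty}^y\frac{\kappa\,\mathbf 1_{|u_0|>\kappa}}{\sqrt{u_0^2-\kappa^2}}\,dz,\qquad \sigma_y(\kappa)=\frac1\pi\int_{-\infty}^y\operatorname{sgn}(u_0)\frac{\kappa\,\mathbf 1_{|u_0|>\kappa}}{\sqrt{u_0^2-\kappa^2}}\,dz, \tag{3}$$

where $\kappa>0$. Write $n=n_{+\infty}$ and

$$\mathcal Gf(\kappa)=\int_0^\infty\log\Big|\frac{\kappa+\eta}{\kappa-\eta}\Big|\,f(\eta)\,d\eta . \tag{4}$$

Given $(x,t)$, we look for a measurable function $\nu$ such that, for almost every $\kappa>0$, some real number $Y=Y(\kappa)$ satisfies the *matching equation*

$$\boxed{\;\nu(\kappa)=n_Y(\kappa),\qquad x=Y+4\kappa^2t+\frac1\kappa\Big[\mathcal G\nu(\kappa)-\mathcal Gn_y(\kappa)\Big]_{y=Y}.\;} \tag{5}$$

Informally, $\nu$ counts the solitons to the left of $x$. The soliton $\kappa$ found at $x$ started at $Y$, and the bracket adds up its collision shifts, as in the kinetic theory of soliton gases [10].

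We will show that $\nu=\nu(x,t,\kappa)$ exists and is unique. Put $\sigma(x,t,\kappa)=\sigma_Y(\kappa)$. This does not depend on the choice of $Y$, because $|\sigma_y-\sigma_{y'}|\le|n_y-n_{y'}|$.

***Theorem 2.*** *Let $u_0\in L^2$ be real, and suppose that its positive part or its negative part is in $L^3$. For every real family $u_0^\varepsilon\to u_0$ in $L^2$, and locally uniformly in $x,x',t\in\mathbb R$,*

$$\int_{-\infty}^x u^\varepsilon(z,t)^2\,dz\;\longrightarrow\;4\int_0^\infty\kappa\,\nu(x,t,\kappa)\,d\kappa, \tag{6}$$

$$\int_x^{x'}u^\varepsilon(z,t)\,dz\;\longrightarrow\;\pi\lim_{\delta\to0}\int_\delta^\infty\big[\sigma(x',t,\kappa)-\sigma(x,t,\kappa)\big]d\kappa . \tag{7}$$

*In particular, $u^\varepsilon(\cdot,t)$ has a weak limit $\bar u(\cdot,t)$ in $L^2$ for every $t$.*

Theorem 2 allows the constant family $u_0^\varepsilon=u_0$. The data in Theorem 1 do depend on $\varepsilon$, as they do in [1].

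The proofs work with logarithms of Jost functions, whose role in the KdV limit was identified in [11]. They also use the classical link between subharmonic growth rates and rotation numbers [12]. Self-adjointness is replaced by a lemma on subharmonic functions with a mirror symmetry. The breathers come from repeated dressing at a fixed eigenvalue, a method developed for the Schrödinger equation in [13].

**Plan of the paper.** Section 2 introduces the linear problem and three lemmas on its growth rates. Section 3 proves Theorem 2, and section 4 uses the same tools to prove Theorem 1. Section 5 lists some open questions. Two technical proofs are given in appendices A and B.

## 2 Growth rates and rotation numbers

We first recall the linear problem attached to (1). We then relate the exponential size of its solutions to the energy $\int u^2$ and to their winding.

Equation (1) preserves Schwartz space and the $L^2$ norm, and its flow extends to a jointly continuous map $\mathbb R\times L^2\to L^2$ [14, Theorem 1.1]. Any $u_0^\varepsilon$ can therefore be replaced by a Schwartz datum whose solution stays $\varepsilon$-close in $L^2$ for $|t|\le1/\varepsilon$. From now on all solutions are Schwartz. We often omit the superscript $\varepsilon$.

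### 2.1 The linear problem

Let $\mathsf K=\begin{pmatrix}1&0\\0&-1\end{pmatrix}$ and $\mathsf J=\begin{pmatrix}0&1\\-1&0\end{pmatrix}$. Equation (1) is the compatibility condition [15] of

$$\begin{aligned}\varepsilon\psi_x&=(\kappa\mathsf K+u\mathsf J)\psi,\\ \varepsilon\psi_t&=-\big[(4\kappa^3+2\kappa u^2)\mathsf K+2\kappa\varepsilon u_x\mathsf{KJ}+(4\kappa^2u+2u^3+\varepsilon^2u_{xx})\mathsf J\big]\psi .\end{aligned} \tag{8}$$

For space-time points $P$ and $Q$, define the transfer matrix by $\psi(P)=T(P,Q)\psi(Q)$. It is entire in $\kappa$, real for real $\kappa$, and has determinant one. It also satisfies $T(-\kappa)^{\mathsf t}=T(\kappa)^{-1}$.

**Jost solutions.** Let $\mathbb H=\{\operatorname{Re}\kappa>0\}$ and $\theta=\kappa x-4\kappa^3t$. The Jost solutions of (8) are

$$\psi_-=e^{\theta/\varepsilon}m_-,\qquad \psi_+=e^{-\theta/\varepsilon}m_+,$$

with $m_-\to(1,0)$ as $x\to-\infty$ and $m_+\to(0,1)$ as $x\to+\infty$. They are holomorphic in $\mathbb H$ and real on $\mathbb R_+=(0,\infty)$. Their Wronskian $a(\kappa)=\det(m_-,m_+)$ is independent of $(x,t)$.

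Since $\varepsilon\partial_x|m_-|^2=-4\operatorname{Re}\kappa\,|m_{-,2}|^2$, the norm $|m_-|$ decreases from $1$ to $|a|$ as $x$ increases. Reflecting $u$ exchanges $m_-$ and $m_+$, up to the order of their components. Hence

$$|m_\pm|\le1,\qquad |a|\le|m_-|\,|m_+| . \tag{9}$$

In the same way, the transfer matrix across a spatial interval of length $l$ has norm at most $e^{l\operatorname{Re}\kappa/\varepsilon}$.

**Rotation.** For $\kappa>0$, let $-\Theta(P,\kappa)/\varepsilon$ be the continuous polar angle of $\psi_-(P)$ that vanishes at $x=-\infty$. It obeys Adler's equation [16],

$$\Theta_x=u-\kappa\sin(2\Theta/\varepsilon). \tag{10}$$

At a fixed time and for $x<x'$, this gives

$$\Big|\Theta(x')-\Theta(x)-\int_x^{x'}u\Big|\le\kappa\,(x'-x), \tag{11}$$

$$|\Theta(x')-\Theta(x)|\le\pi\varepsilon+\frac{\pi}{4\kappa}\int_x^{x'}u^2 . \tag{12}$$

To obtain (12), let $g$ be the positive part of $\sin(2\Theta/\varepsilon)$. Then $g\Theta_x=ug-\kappa g^2\le u^2/4\kappa$, while $\int g\,d\Theta=\varepsilon$ over each period $\pi\varepsilon$. The negative part handles decreasing $\Theta$.

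By (12), the functions $\Theta(P,\cdot)$ are locally bounded on $\mathbb R_+$, uniformly in $\varepsilon$. Their limits will be understood in the local weak-$*$ sense, and any such limit is $O(1/\kappa)$.

### 2.2 Three lemmas

Limits of functions on $\mathbb H$ will be taken in $L^1_{\rm loc}$. We use standard potential theory [17], including the fact that subharmonic functions bounded in $L^1_{\rm loc}$ form a precompact family.

Every nonnegative superharmonic function on $\mathbb H$ has a Riesz decomposition

$$p=\mathcal G\mu+H,\qquad \mathcal G\mu(\kappa)=\int\log\Big|\frac{\kappa+\bar\zeta}{\kappa-\zeta}\Big|\,d\mu(\zeta),$$

where $\mu=-\Delta p/2\pi$ and $H\geq0$ is harmonic. Functions on $\mathbb R_+$ are identified with measures, so this extends (4). Integration along a vertical line gives

$$\int_{\mathbb R}p(c+i\xi)\,d\xi=2\pi\int\min(c,\operatorname{Re}\zeta)\,d\mu+I . \tag{13}$$

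Here $I\in[0,\infty]$ comes from $H$. By the Poisson representation it is independent of $c$, and it vanishes only if $H=0$.

In the next two lemmas, the points may depend on $\varepsilon$.

***Lemma 1 (energy).*** *Let $p^\varepsilon$ be one of*

$$-\varepsilon\log|m_-(x,t)|,\qquad-\varepsilon\log|m_+(x,t)|,\qquad (x'-x)\operatorname{Re}\kappa-\varepsilon\log\|T((x',t),(x,t))\|.$$

*Let $E^\varepsilon$ be the integral of $u(\cdot,t)^2$ over $(-\infty,x)$, $(x,\infty)$ or $(x,x')$ respectively. If $E^\varepsilon\to E$, then $p^\varepsilon$ is precompact, and each limit is a nonnegative superharmonic function with*

$$4\int\operatorname{Re}\zeta\,d\mu+\frac2\pi I\le E . \tag{14}$$

*Proof.* Each $p^\varepsilon$ is nonnegative and superharmonic. By reflection it suffices to treat the first and third cases. Let $e^{\kappa z/\varepsilon}m(z)$ solve the first equation in (8), with $m=(1,0)$ at the left end of the interval. At the right end,

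$$m_1=1-\frac1{\varepsilon^2}\iint_{z'<z}e^{-2\kappa(z-z')/\varepsilon}u(z)u(z')m_1(z')\,dz'dz=1-\frac{E^\varepsilon+o(1)}{2\kappa\varepsilon} \tag{15}$$

as $\kappa\to+\infty$ with $\varepsilon$ fixed. Hence $\limsup\kappa\,p^\varepsilon(\kappa)\le E^\varepsilon/2$. Superharmonicity gives

$$p^\varepsilon(c+R)\ge\frac1\pi\int\frac{R}{R^2+\xi^2}\,p^\varepsilon(c+i\xi)\,d\xi .$$

Multiply by $R$ and let $R\to\infty$. This yields $\int p^\varepsilon(c+i\xi)d\xi\le\pi E^\varepsilon/2$, which implies precompactness. By Fatou's lemma the bound passes to the limit for almost every $c$. Now let $c\to\infty$ in (13). ∎

***Lemma 2 (winding).*** *If $\varepsilon\log|m_-(P)|\to s$ and $\Theta(P,\cdot)\to\vartheta$, then $\vartheta'$ is a measure on $\mathbb R_+$ and*

$$\frac1\pi|\vartheta'|\le\frac1{2\pi}\Delta s . \tag{16}$$

*The same holds for limits of $\varepsilon\log\|T(P,Q)\|$ and $\Theta(P,\cdot)-\Theta(Q,\cdot)$.*

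*Proof.* Let $v:\mathbb H\to\mathbb C^2\setminus\{0\}$ be holomorphic and real on $\mathbb R_+$. The function $g_v=\log\max_\pm|v_1\pm iv_2|$ is subharmonic, and it differs from $\log|v|$ by at most $\log\sqrt2$.

Near the axis, write $v_1\pm iv_2=\rho e^{\pm i\omega}$, where $\omega$ extends the polar angle holomorphically. Then $g_v=\log|\rho|+|\operatorname{Im}\omega|$, so $\Delta g_v\ge2|\omega'|\,d\kappa$. Take $v=m_-(P)$, multiply by $\varepsilon$, and pass to the limit in distributions.

For the second statement, take $v=T(\cos\gamma,\sin\gamma)$ and average over $\gamma$. Jensen's formula, applied to each row of $T$, shows that the average of $\log|v|$ is $\log\|T\|+O(1)$. Two real solutions of (8) are parallel everywhere or nowhere, so the angles they sweep between $Q$ and $P$ differ by less than $\pi$. The average of $-\varepsilon\omega$ is therefore $\Theta(P)-\Theta(Q)+O(\varepsilon)$, and the same passage to the limit applies. ∎

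If $w$ is a difference of subharmonic functions, let $[w]$ be the density of the absolutely continuous part of $\Delta w/2\pi$ restricted to $\mathbb R_+$. Call $w$ *even* if $w(\bar\kappa)=w(\kappa)$. The following lemma is proved in appendix A.

***Lemma 3 (selection).*** *If $A$ and $B$ are even differences of subharmonic functions, then at almost every point of $\mathbb R_+$ the density $[\max(A,B)]$ equals $[A]$ or $[B]$.*

## 3 The limit of regular families

We now prove Theorem 2. The $L^3$ hypothesis serves only to determine the growth rates at $t=0$. Once these are known, the rest of the argument applies to any $u_0\in L^2$.

### 3.1 The initial line

With the square root of nonnegative real part, one has

$$\mathcal Gn_y(\kappa)=\int_{-\infty}^y\Big(\operatorname{Re}\kappa-\operatorname{Re}\sqrt{\kappa^2-u_0^2}\Big)dz . \tag{17}$$

Indeed, for each value of $u_0$ the two integrands have the same Laplacian, and both vanish on $\partial\mathbb H$ and at infinity. The integrand is at most $u_0^2/\operatorname{Re}\kappa$. Thus $\mathcal Gn_y$ is continuous on $\mathbb H$ and depends continuously on $u_0\in L^2$. Direct integration also gives

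$$4\int\eta\,n_y\,d\eta=\int_{-\infty}^yu_0^2,\qquad\int\eta^2n\,d\eta=\frac2{3\pi}\int|u_0|^3 . \tag{18}$$

Define $h_y=y\operatorname{Re}\kappa-\mathcal Gn_y$. As a function of $y$, it is continuous and nondecreasing, and it runs from $-\infty$ to $+\infty$. The matching equation (5) becomes

$$\nu(\kappa)=n_Y(\kappa),\qquad F(\kappa)=h_Y(\kappa),\qquad\text{where }F=\operatorname{Re}\theta-\mathcal G\nu . \tag{19}$$

Two estimates hold for every family $u_0^\varepsilon\to u_0$ in $L^2$. They are proved in appendix B.

***Lemma 4.*** *Let $y^\varepsilon\to y\in(-\infty,+\infty]$.*

*(i) For $\kappa>0$, $\ \Theta((y^\varepsilon,0),\kappa)\to\pi\int_\kappa^\infty\sigma_y$.*

*(ii) For non-real $\kappa\in\mathbb H$, $\ \limsup\varepsilon\log|m_-(y^\varepsilon,0)|\le-\mathcal Gn_y$.*

We call the family *regular* if, for every rational $y$,

$$\varepsilon\log|m_-(y,0)|\to-\mathcal Gn_y,\qquad\varepsilon\log|m_+(y,0)|\to-\mathcal G(n-n_y),\qquad\varepsilon\log|a|\to-\mathcal Gn . \tag{20}$$

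***Proposition 1.*** *Under the hypothesis of Theorem 2, every family is regular. Moreover, every real $u_0\in L^2$ is the limit of some regular family.*

*Proof.* Let $y^\varepsilon\to y$, and let $p=\mathcal G\mu+H$ be a subsequential limit of $-\varepsilon\log|m_-(y^\varepsilon,0)|$. Lemmas 2 and 4 give $\mu\ge|\sigma_y|$ and $e:=p-\mathcal Gn_y\ge0$. Combining (13), (14) and (18),

$$\int e(c+i\xi)\,d\xi\le2\pi\int_c^\infty(\eta-c)\,(n_y-|\sigma_y|)\,d\eta .$$

Let $n^\pm$ be the densities $n$ of the positive and negative parts of $u_0$. Then $n_y-|\sigma_y|\le2\min(n^+,n^-)$, which has a finite second moment by (18). The right-hand side is therefore $o(1/c)$.

On the other hand, $e$ is superharmonic in the open first quadrant. If it does not vanish there, the minimum principle bounds it below, for large $|\kappa|$, by a positive multiple of the Green function

$$\log\Big|\frac{\kappa^2+i}{\kappa^2-i}\Big|\sim\frac{2\operatorname{Im}\kappa^2}{|\kappa|^4}.$$

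Its integral over $c\le\xi\le2c$ is then at least a positive multiple of $1/c$, a contradiction. Since $e$ is even, $e=0$.

This proves the first limit in (20), and reflection proves the second. For the third, recall that $|m_-|$ decreases to $|a|$. Choose $y^\varepsilon\to\infty$ so fast that $\varepsilon\log|m_-(y^\varepsilon,0)|-\varepsilon\log|a|\to0$.

For general $u_0$, take Schwartz functions $v_k\to u_0$ in $L^2$. Each constant family $v_k$ is regular, and the limits in (20) are continuous in the profile. By a diagonal argument, $u_0^\varepsilon=v_{k(\varepsilon)}$ is regular if $k(\varepsilon)\to\infty$ slowly enough. ∎

Theorem 2 now reduces to the next statement, which occupies sections 3.2 and 3.3.

***Proposition 2.*** *For every real $u_0\in L^2$ and every $(x,t)$, equation (5) has a unique solution $\nu$. Formulas (6) and (7) hold locally uniformly for every regular family.*

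### 3.2 The local spectrum stays real

Take a regular family and points $P^\varepsilon\to P=(x,t)$. Letting the points vary will give local uniformity. By Lemma 1, along a subsequence,

$$\varepsilon\log|m_\pm(P^\varepsilon)|\to s_\pm,\qquad\Theta(P^\varepsilon,\cdot)\to\vartheta .$$

The functions $s_\pm$ are even, subharmonic and nonpositive, and $s_-+s_+\ge-\mathcal Gn$ by (9). A priori their Laplacians could charge any part of $\mathbb H$. Our first task is to exclude this.

Fix a rational $y$ and put $Q=(y,0)$. Expanding a vector in the basis $\psi_\pm(Q)$ gives

$$\max_\pm\frac{|\psi_\pm(P^\varepsilon)|}{|\psi_\pm(Q)|}\le\|T(P^\varepsilon,Q)\|\le\frac{2|\psi_-(Q)||\psi_+(Q)|}{|a|}\,\max_\pm\frac{|\psi_\pm(P^\varepsilon)|}{|\psi_\pm(Q)|}.$$

By (20), $\varepsilon$ times the logarithm of the prefactor tends to zero. Hence $\varepsilon\log\|T(P^\varepsilon,Q)\|$ converges to $G_y=\max(A_y,B_y)$, where

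$$A_y=\operatorname{Re}\theta+s_--h_y,\qquad B_y=-\operatorname{Re}\theta+s_++h_y+\mathcal Gn . \tag{21}$$

As a limit of subharmonic functions, $G_y$ satisfies $[G_y]\ge0$. Lemma 3 then says that, for almost every $\kappa$ and all rational $y$,

$$[s_-]\ge n_y\qquad\text{or}\qquad n_y\ge n-[s_+].$$

For almost every $\kappa$, the function $y\mapsto n_y(\kappa)$ runs continuously from $0$ to $n(\kappa)$. If the interval $\big([s_-],\,n-[s_+]\big)$ were nonempty, it would contain $n_y$ for some rational $y$. So $[s_-]+[s_+]\ge n$, and the Riesz decomposition yields

$$\mathcal Gn\ge-s_--s_+\ge\mathcal G[s_-]+\mathcal G[s_+]\ge\mathcal Gn .$$

Equality holds throughout. With $\nu=[s_-]$, we conclude that

$$\boxed{\;s_-=-\mathcal G\nu,\qquad s_+=-\mathcal G(n-\nu),\qquad0\le\nu\le n,\qquad G_y=|F-h_y|.\;} \tag{22}$$

### 3.3 Recovering the wave

**The matching equation.** Whenever $0\le\nu\le n$, the potentials $\mathcal G\nu$ and $\mathcal G(n-\nu)$ are lower semicontinuous and have a continuous sum. Hence $F$ is continuous.

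Subharmonicity of $G_y$ on the open sets $\{F>h_y\}$ and $\{F<h_y\}$ gives

$$(F-h_y)(\nu-n_y)\ge0 .$$

For almost every $\kappa$ this holds for all rational $y$, and then for all real $y$ by continuity. Choose $Y$ with $h_Y+n_Y=F+\nu$. At $y=Y$ the two factors are opposite, so both vanish. Thus $\nu$ solves (19).

**Uniqueness.** Let $\tilde\nu$ be another solution, and put $W=F-\tilde F=\mathcal G(\tilde\nu-\nu)$. At almost every real point where $W>0$ we have $Y>\tilde Y$, hence $\nu\ge\tilde\nu$. So $W$ is subharmonic on the open set $\{W>0\}$, and $\max(W,0)$ is subharmonic on $\mathbb H$. It is bounded by the Green potential $\mathcal Gn$, so it vanishes. By symmetry $W=0$ and $\nu=\tilde\nu$. In particular, (22) does not depend on the subsequence.

**Energy.** Lemma 1 gives

$$4\int\kappa\nu\le\liminf\int_{-\infty}^{x^\varepsilon}u^2,\qquad4\int\kappa(n-\nu)\le\liminf\int_{x^\varepsilon}^\infty u^2 .$$

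By (18) and conservation of the $L^2$ norm, the left-hand sides add up to the limit of the total energy. This proves (6).

**Sign.** Put $\sigma=-\vartheta'/\pi$. Lemmas 2 and 4 give $|\sigma-\sigma_y|\le\Delta G_y/2\pi$ for rational $y$. The right-hand side is absolutely continuous on $\mathbb R_+\cap\{F\ne h_y\}$, and these sets cover $\mathbb R_+$. Hence $\sigma$ is a function, and Lemma 3 gives

$$|\sigma-\sigma_y|\le|\nu-n_y| .$$

Again this extends to all real $y$, and $y=Y$ yields $\sigma=\sigma_Y$. Since $\vartheta$ vanishes at infinity, $\vartheta(\kappa)=\pi\int_\kappa^\infty\sigma$. Apply this at two points with the same time, insert it in (11), and let $\kappa\to0$. This proves (7), Proposition 2 and Theorem 2. ∎

**An example.** The limit (6) depends only on $|u_0|$, whereas (7) remembers the signs. Let $u_0=b\,s(x)$ on $[-L,L]$ and zero elsewhere, with $b>0$ and any measurable $s=\pm1$. For $|x|+6b^2|t|<L$, equation (19) is solved by

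$$F=\operatorname{Re}\Big[-L\kappa+\big(x+L-(4\kappa^2+2b^2)t\big)\sqrt{\kappa^2-b^2}\Big],$$

with $Y=x-(12\kappa^2-6b^2)t$ for $\kappa<b$. In this region $u^2$ converges weakly to $b^2$, and

$$\bar u(x,t)=\int_0^b s\big(x-(6b^2-12k^2)t\big)\,dk .$$

A single jump thus spreads over $|x|<6b^2|t|$. This is the regime of the trigonometric bores of [9].

## 4 Breathers and the failure of the limit

We turn to Theorem 1. By Proposition 1, the profile $u_*$ has a regular family. We construct a second family made of breathers, show that it also converges to $u_*$, and then separate the two at positive times.

We need the densities (3) of $u_*$. The set $\{|u_*|>\kappa\}$ is, up to the origin, the interval $|y|<X(\kappa)=2\operatorname{Im}(\kappa^2-i)^{-1/2}$. Therefore

$$\int_0^{X(\kappa)}\sqrt{u_*^2-\kappa^2}\,dy=\int_{\kappa^2}^\infty\operatorname{Im}\frac{1}{\sqrt{(r-\kappa^2)(r-i)}}\,dr=\arctan\kappa^{-2}.$$

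Differentiating shows that $n=2n_*$ and $n_0=-\sigma_0=n_*$, where

$$n_*(\kappa)=\frac{2\kappa}{\pi(1+\kappa^4)},\qquad\int_{-\infty}^0u_*^2=4\int\kappa\,n_*=2\sqrt2 . \tag{23}$$

For $|y|\le X(\kappa)$ we have $h_y(\kappa)=h_0(\kappa)$, while $n_y(\kappa)$ increases from $0$ to $2n_*$. Equation (19) thus says that, on $\mathbb R_+$,

$$0\le\nu\le2n_*,\qquad\nu=0\ \text{ where }F<h_0,\qquad\nu=2n_*\ \text{ where }F>h_0 . \tag{24}$$

### 4.1 Breathers of order $N$

**Dressing.** For the moment, replace $u\mathsf J$ in the first equation of (8) by $\mathsf U=\begin{pmatrix}0&q\\-\bar q&0\end{pmatrix}$, with $q$ complex and Schwartz. Let $\zeta\in\mathbb H$, and let $\varphi$ be a solution at $\kappa=\zeta$ that is proportional to neither Jost solution. Let $\Pi(x)$ be the orthogonal projection on $\varphi(x)$.

The Darboux transformation [18] multiplies solutions by

$$\mathsf D=1+(b_\zeta-1)\Pi,\qquad b_\zeta(\kappa)=\frac{\kappa-\zeta}{\kappa+\bar\zeta},$$

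and changes $\mathsf U$ to $\mathsf U+2\operatorname{Re}\zeta\,[\mathsf K,\Pi]$. Since $\varphi$ grows at both ends, $\Pi$ tends rapidly to $\operatorname{diag}(0,1)$ at $-\infty$ and to $\operatorname{diag}(1,0)$ at $+\infty$. The new potential is therefore Schwartz, and its Jost solutions are $\mathsf D\psi_\pm$.

Set $\varepsilon=1/N$ and $\zeta=e^{i\pi/4}$, and let $\Pi_\pm$ be the orthogonal projections on $(1,\pm i)$. Starting from $q=0$, dress $N$ times at $\zeta$ with $\varphi(0)=(1,i)$. Then dress $N$ times at $\bar\zeta$ with $\varphi(0)=(1,-i)$. Each step is allowed, because at the origin both Jost solutions have a nonzero component orthogonal to $\varphi(0)$.

The resulting matrix $\mathsf M=(m_-,m_+)$ is rational in $\kappa$ and tends to $1$ at infinity. At $x=0$ it equals

$$\mathsf M_0=b_\zeta^N\,\Pi_++b_{\bar\zeta}^N\,\Pi_-,\qquad\text{so that}\qquad a=(b_\zeta b_{\bar\zeta})^N . \tag{25}$$

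**Symmetry.** The matrix $\mathsf M_0$ determines such a potential uniquely. Indeed, for two of them, $\mathsf M\mathsf M'^{-1}=TT'^{-1}$ is entire and tends to $1$, so it equals $1$. Comparison with $\overline{\mathsf M(x,\bar\kappa)}$ shows that $q$ is real. Comparison with $\mathsf J\mathsf M(-x,\kappa)\mathsf J^{-1}$ shows that it is odd. We take $u_0^\varepsilon=q$.

**Data at the origin $O=(0,0)$.** For real $\kappa$ we have $m_-(O)=(\operatorname{Re}b_\zeta^N,-\operatorname{Im}b_\zeta^N)$ and $\arg b_\zeta=\arg(\kappa^2-i)$. Use (12) to fix the branch of the angle, and (15) to compute the energy. The result is

$$\Theta(O,\kappa)=-\arctan\kappa^{-2},\qquad\int_{-\infty}^0(u_0^\varepsilon)^2=2\sqrt2 . \tag{26}$$

For complex $\kappa$, both $|m_\pm(O)|^2$ equal $\frac12(|b_\zeta|^{2N}+|b_{\bar\zeta}|^{2N})$. Hence

$$\varepsilon\log|m_\pm(O)|\to\log\max(|b_\zeta|,|b_{\bar\zeta}|)=-\mathcal Gn_*=h_0 . \tag{27}$$

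To check the middle equality, note that $|b_\zeta/b_{\bar\zeta}|=|\kappa^2-i|/|\kappa^2+i|$. The logarithm of the maximum is therefore harmonic off the axis and has density $n_*$ on it. It also vanishes on $\partial\mathbb H$ and at infinity.

Finally, $\alpha:=\varepsilon\log|a|=\log|b_\zeta b_{\bar\zeta}|$ is harmonic except at $\zeta$ and $\bar\zeta$, and it equals $2h_0$ on $\mathbb R_+$.

### 4.2 Strong convergence at time zero

***Proposition 3.*** *These data converge to $u_*$ in $L^2$.*

*Proof.* Fix $x<0$ and put $P=(x,0)$. Along a subsequence, the energies in $(-\infty,x)$ and $(x,0)$ converge, and

$$-\varepsilon\log|m_-(P)|\to p_1,\qquad|x|\operatorname{Re}\kappa-\varepsilon\log\|T(O,P)\|\to p_2,$$

$$\varepsilon\log|\psi_+(P)|\to S,\qquad\Theta(P,\cdot)\to\vartheta .$$

Let $\mu_j$ and $I_j$ be the Riesz data of $p_j$, and put $\tau=\vartheta'/\pi$. Lemma 2 and (26) give $|\tau|\le\mu_1$ and $|n_*-\tau|\le\mu_2$. By (23), Lemma 1 and (26),

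$$2\sqrt2\le4\int\kappa\,\big(|\tau|+|n_*-\tau|\big)\le4\int\operatorname{Re}\kappa\,d(\mu_1+\mu_2)\le2\sqrt2-\frac2\pi(I_1+I_2).$$

All these inequalities are equalities. So $0\le\tau\le n_*$, $p_1=\mathcal G\tau$ and $p_2=\mathcal G(n_*-\tau)$. Put $F=x\operatorname{Re}\kappa-\mathcal G\tau$. Since $\|T^{-1}\|=\|T\|$, we obtain

$$\varepsilon\log|\psi_-(P)|\to F,\qquad\varepsilon\log\|T(P,O)\|\to h_0-F\ge0 .$$

Next, write $\psi_+(O)=c\,\psi_-(O)+v$ with $v\perp\psi_-(O)$. Then $|c|\le1$ and $|v|=|a|/|\psi_-(O)|$. Transporting this identity to $P$ and using (27) gives

$$S\le\max(F,\alpha-F).$$

By (9) we also have $S\ge\alpha-F$. On the open set $\{2F<\alpha\}$, the function $-F=S-\alpha$ is thus subharmonic, so $F$ is harmonic there. On the real axis this says that $\tau=0$ where $F<h_0$.

Hence $\tau$ solves (24) at the point $(x,0)$. So does $n_x$, with $Y=x$. Uniqueness gives $\tau=n_x$, that is, $\vartheta(\kappa)=\pi\int_\kappa^\infty\sigma_x$.

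Letting $\kappa\to0$ in (11), we find $\int_x^0u_0^\varepsilon\to\int_x^0u_*$ for every $x<0$. By oddness, $u_0^\varepsilon$ converges weakly to $u_*$. Their $L^2$ norms agree by (23) and (26), so the convergence is strong. ∎

### 4.3 Separation at positive times

Fix $t>0$. We show that the breathers vanish far to the right, whereas the regular limit does not.

**The breathers.** At any point $P$,

$$\mathsf M(P)=T(P,O)\,\mathsf M_0\,e^{-\theta\mathsf K/\varepsilon}.$$

This matrix is meromorphic on $\mathbb C$, bounded on $\mathbb H$, and satisfies $\mathsf M(-\kappa)^{\mathsf t}=\mathsf M(\kappa)^{-1}$. It is therefore bounded at infinity, hence rational. By (25), the only poles of $m_-/a$ are $\zeta$ and $\bar\zeta$. Since $m_{-,2}\sim-u/2\kappa$ at infinity, $u(P)$ is $-2$ times the sum of the residues of $m_{-,2}/a$.

Equation (25) also shows that $\psi_-+i\psi_+$ vanishes to order $N$ at $\zeta$, and that $\psi_--i\psi_+$ does so at $\bar\zeta$. In the residues we may thus replace $m_-$ by $\mp ie^{-2\theta/\varepsilon}m_+$. Integrate over circles of radius $1/2$, on which $\operatorname{Re}\kappa\ge1/5$ and $|m_+|\le1$. For $x>0$ this gives

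$$|u^\varepsilon(x,t)|\le2\,e^{-(2x/5-C_t)/\varepsilon}, \tag{28}$$

where $C_t$ is independent of $x$ and $\varepsilon$. So $u^\varepsilon(\cdot,t)\to0$ in $L^2(x,\infty)$ for large $x$.

**The regular family.** Take $x>\sqrt2$, and write the solution of (24) as $\nu=n_*(1+\chi)$ with $|\chi|\le1$. Then $\sigma=-n_*(1-|\chi|)$. Moreover, $\chi=\operatorname{sgn}W$ wherever

$$W:=F-h_0=\theta-\mathcal G(n_*\chi)$$

is nonzero. By (17), $\mathcal Gn_*\le\sqrt2\,\kappa$ on the axis. Hence $\chi=1$ for small $\kappa$ and $\chi=-1$ for large $\kappa$. We claim that $|\chi|<1$ on a set of positive measure.

Use the variable $r=\log\kappa$. Then $W=\theta-k*(\rho\chi)$, where

$$\rho(r)=\frac1{\pi\cosh2r},\qquad k(r)=\log\coth\frac{|r|}2,\qquad\hat k(\xi)=\frac{\pi\tanh(\pi\xi/2)}{\xi}\asymp\frac1{1+|\xi|}.$$

For $|h|\le1$, put $\delta f=f(\cdot+h)-f$ and $g=\rho\,\delta\chi$. The function $g$ is supported in a fixed compact set. Monotonicity of the sign gives $\int g\,\delta W\ge0$, that is,

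$$\langle k*g,g\rangle\le\big\langle\delta\theta-k*\big(\chi(\cdot+h)\,\delta\rho\big),\,g\big\rangle\le C|h|\,\|g\|_{H^{-1/2}} .$$

Thus $\|g\|_{H^{-1/2}}\le C|h|$, so that $\chi'\in H^{-1/2}$. It follows that $\int_{-1}^1\|\delta\chi\|_2^2\,h^{-2}dh<\infty$. If $|\chi|$ were $1$ almost everywhere, we would have $\|\delta\chi\|_2^2=2\|\delta\chi\|_1\ge4|h|$, and this integral would diverge. The claim follows.

As $x'\to\infty$, the function $\chi$ attached to $(x',t)$ tends to $1$ pointwise. Formula (7) and dominated convergence now give

$$\lim_{x'\to\infty}\int_x^{x'}\bar u(z,t)\,dz=\pi\int n_*(1-|\chi|)\,d\kappa>0\qquad\text{for every }x>\sqrt2 . \tag{29}$$

**End of the proof of Theorem 1.** Use the breathers when $1/\varepsilon$ is an integer, and a regular family otherwise. By Proposition 3, the combined family converges to $u_*$ in $L^2$.

By (28) and (29), there is a bounded interval on which $u^\varepsilon(\cdot,t)$ tends to zero in $L^2$ along the breathers, but has a nonzero weak limit along the regular family. So $u^\varepsilon(\cdot,t)$ does not converge. By weak lower semicontinuity of weighted $L^2$ norms, its square does not converge either. ∎

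## 5 Conclusion and outlook

For profiles in $L^2\cap L^p$, convergence of the data in $L^2$ guarantees a zero-dispersion limit of the focusing mKdV equation exactly when $p\ge3$. The limit is then given by (5)–(7).

The exponent comes from the $|\kappa|^{-2}$ decay of the Green function of a quadrant. Moving eigenvalues off the axis without adding energy requires solitons of both signs, with a density of order $\kappa^{-3}$ at large $\kappa$. The profile $u_*$ supplies exactly this amount.

Two questions remain open. We have not decided whether the limit can fail for a single $\varepsilon$-independent datum in $L^2$. By Theorem 2, such a datum would have both its positive and its negative part outside $L^3$. We have also not treated periodic data, for which the bounds (9) need a substitute. Lemmas 2 and 3 are local and remain available in that setting.

## A Proof of the selection lemma

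Put $w_1=\max(A,B)-A$ and $w_2=\max(A,B)-B$. These functions are even and nonnegative, their Laplacians are measures, and $\min(w_1,w_2)=0$. We must show that $[w_1][w_2]=0$ almost everywhere.

Let $\ell$ be length measure on the real axis. By differentiation of measures, almost every $\kappa_0>0$ satisfies

$$\big|\Delta w_j/2\pi-c_j\ell\big|\big(\{|\kappa-\kappa_0|<r\}\big)=o(r),\qquad c_j=[w_j](\kappa_0),\quad j=1,2 .$$

On the unit disc we may therefore write

$$\frac{w_j(\kappa_0+rz)}r=\pi c_j|\operatorname{Im}z|+H_j^r(z)+e_j^r(z).$$

Here $H_j^r$ is harmonic, and $e_j^r$ is the logarithmic potential of a measure whose total variation tends to zero. Thus $e_j^r\to0$ in $L^1$.

Since $w_j\ge0$, the mean value property bounds $H_j^r$ from below on $|z|<1/2$. By Harnack's theorem, along a subsequence each $H_j^r$ tends there to a harmonic function or to $+\infty$. Along a further subsequence, the rescaled $w_j$ converge almost everywhere to even functions $W_j$ with $\min(W_1,W_2)=0$.

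One of them, say $W_1$, vanishes on a set of positive area in the upper half-disc. It is then finite and harmonic on that half-disc, so it vanishes on all of it. By evenness it vanishes on the whole disc. Hence $c_1=0$. ∎

## B Proof of Lemma 4

**Rotation.** Put $r(b)=\operatorname{sgn}(b)\sqrt{(b^2-\kappa^2)_+}$, so that $\pi\int_\kappa^\infty\sigma_y=\int_{-\infty}^yr(u_0)$.

For constant $u=b$, every solution of (10) advances by $l\,r(b)$ over a length $l$, up to an error $\pi\varepsilon$. Indeed, if $|b|\le\kappa$ it is trapped between equilibria. Otherwise it advances by $\pm\pi\varepsilon$ over each length $\pi\varepsilon/|r(b)|$.

Fix large numbers $L$ and $R$. Cut $[-L,\min(y^\varepsilon,L)]$ into intervals of length $R\varepsilon$ and one remainder. Let $v^\varepsilon$ equal the average of $u_0$ on each piece. By Gronwall's inequality, the total increment of $\Theta$ differs from $\int r(v^\varepsilon)$ by at most

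$$\frac{2\pi L}R+\pi\varepsilon+e^{2\kappa R}\,\|u_0^\varepsilon-v^\varepsilon\|_{L^1}.$$

The last norm tends to zero. Also $\int r(v^\varepsilon)\to\int r(u_0)$ on this range, because $r$ is continuous and $|r(b)|\le|b|$. Outside $[-L,L]$, use (12) and $|r(b)|\le b^2/\kappa$. Letting $\varepsilon\to0$, then $R\to\infty$, then $L\to\infty$ proves (i).

**Growth.** Fix a non-real $\kappa\in\mathbb H$. The matrix $\kappa\mathsf K+b\mathsf J$ has eigenvalues $\pm\lambda(b)$, where $\lambda(b)=\sqrt{\kappa^2-b^2}$. The ratio $(|\kappa|+|b|)/|\lambda(b)|$ is bounded for real $b$. Hence the spectral projections are uniformly bounded, and $\lambda$ is Lipschitz.

Let $T$ be the transfer matrix across a compact interval $\Lambda\subset(-\infty,y)$, and let $v$ be a step function on $\Lambda$. Gronwall's inequality on each step gives

$$\limsup\varepsilon\log\|T\|\le\int_\Lambda\operatorname{Re}\lambda(v)+C_\kappa\|u_0-v\|_{L^1(\Lambda)} .$$

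Let $v\to u_0$ in $L^1(\Lambda)$. Since $|m_-|$ is nonincreasing and at most one,

$$\limsup\varepsilon\log|m_-(y^\varepsilon,0)|\le\int_\Lambda\big(\operatorname{Re}\lambda(u_0)-\operatorname{Re}\kappa\big).$$

Let $\Lambda$ increase to $(-\infty,y)$ and use (17). This proves (ii). ∎

## References

[1] P. D. Lax and C. D. Levermore, "The small dispersion limit of the Korteweg–de Vries equation I–III," *Comm. Pure Appl. Math.* **36** (1983).

[2] S. Venakides, "The zero dispersion limit of the Korteweg–de Vries equation for initial potentials with non-trivial reflection coefficient," *Comm. Pure Appl. Math.* **38** (1985).

[3] P. Deift, S. Venakides and X. Zhou, "New results in small dispersion KdV by an extension of the steepest descent method for Riemann–Hilbert problems," *Int. Math. Res. Not.* (1997).

[4] S. Jin, C. D. Levermore and D. W. McLaughlin, "The semiclassical limit of the defocusing NLS hierarchy," *Comm. Pure Appl. Math.* **52** (1999).

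[5] "Hydrodynamic large deviations for the Airy lines and the zero dispersion limit of the Kadomtsev–Petviashvili equation," arXiv:2612.23660.

[6] N. M. Ercolani, S. Jin, C. D. Levermore and W. D. MacEvoy, "The zero-dispersion limit for the odd flows in the focusing Zakharov–Shabat hierarchy," *Int. Math. Res. Not.* (2003), no. 47, 2529–2564.

[7] S. Kamvissis, K. D. T.-R. McLaughlin and P. D. Miller, *Semiclassical Soliton Ensembles for the Focusing Nonlinear Schrödinger Equation*. Princeton University Press, 2003.

[8] N. Hatzizisis and S. Kamvissis, "Semiclassical WKB problem for the non-self-adjoint Dirac operator with a multi-humped decaying potential," arXiv:2106.07253.

[9] T. R. Marchant, "Undular bores and the initial-boundary value problem for the modified Korteweg–de Vries equation," *Wave Motion* **45** (2008). • A. M. Kamchatnov et al., "Undular bore theory for the Gardner equation," *Phys. Rev. E* **86** (2012) 036605.

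[10] V. E. Zakharov, "Kinetic equation for solitons," *Sov. Phys. JETP* **33** (1971). • G. A. El, "The thermodynamic limit of the Whitham equations," *Phys. Lett. A* **311** (2003). • B. Doyon, H. Spohn and T. Yoshimura, "A geometric viewpoint on generalized hydrodynamics," *Nucl. Phys. B* **926** (2018).

[11] N. M. Ercolani, C. D. Levermore and T. Zhang, "The behavior of the Weyl function in the zero-dispersion KdV limit," *Commun. Math. Phys.* **183** (1997) 119–143.

[12] R. Johnson and J. Moser, "The rotation number for almost periodic potentials," *Commun. Math. Phys.* **84** (1982). • W. Craig and B. Simon, "Subharmonicity of the Lyaponov index," *Duke Math. J.* **50** (1983).

[13] D. Bilman and P. D. Miller, "A robust inverse scattering transform for the focusing nonlinear Schrödinger equation," *Comm. Pure Appl. Math.* **72** (2019). • D. Bilman and R. Buckingham, "Large-order asymptotics for multiple-pole solitons of the focusing nonlinear Schrödinger equation," *J. Nonlinear Sci.* **29** (2019).

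[14] B. Harrop-Griffiths, R. Killip and M. Vişan, "Sharp well-posedness for the cubic NLS and mKdV in $H^s(\mathbb R)$," *Forum Math. Pi* **12** (2024), arXiv:2003.05011.

[15] M. J. Ablowitz, D. J. Kaup, A. C. Newell and H. Segur, "The inverse scattering transform: Fourier analysis for nonlinear problems," *Stud. Appl. Math.* **53** (1974).

[16] R. Adler, "A study of locking phenomena in oscillators," *Proc. IRE* **34** (1946) 351–357.

[17] T. Ransford, *Potential Theory in the Complex Plane*. Cambridge University Press, 1995. • L. Hörmander, *Notions of Convexity*. Birkhäuser, 1994, chapter III.

[18] V. B. Matveev and M. A. Salle, *Darboux Transformations and Solitons*. Springer, 1991.
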